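# Simplicial and simple 3-polytopes fit on a polynomial grid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every simplicial and every simple 3-polytope with $n$ vertices can be realized with integer coordinates bounded by a polynomial in $n$. The best previous bounds for both classes were exponential. We also prove that every 3-polytope has a realization in the unit ball in which each vertex is at distance at least $n^{-O(1)}$ from the plane of each facet not containing it. The main step is to construct polynomially bounded edge weights for which Tutte's drawing has polynomial resolution.

## 1. Introduction

By Steinitz's theorem, every 3-connected planar graph is the graph of a convex 3-polytope, which can be chosen to have integer vertices. Ziegler [Z] asked whether coordinates of size polynomial in the number $n$ of vertices always suffice.

### Previous results

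Onn and Sturmfels [OS] proved the bound $n^{169n^3}$, and Richter-Gebert [RG] improved it to $2^{O(n^2)}$. The best general bound is $O(147.71^n)$, or $O(27.94^n)$ if there is a triangular facet. It is due to Ribó Mor, Rote and Schulz [RRS], combined with an estimate of Buchin and Schulz [BS]. The known lower bound is $\Omega(n^{3/2})$; see [RRS].

For simplicial polytopes, Pak and Wilson [PW] obtained a grid of size $4n^3\times 8n^5\times(500n^8)^n$, with a better third factor for special triangulations. Schulz [Sz], following Chrobak, Goodrich and Tamassia [CGT], showed that for any 3-polytope one coordinate can be made linear in $n$.

Polynomial bounds in all three coordinates were known only for special families. Demaine and Schulz [DS] proved one for stacked polytopes, and Igamberdiev and Schulz [IS] proved one for their duals. The paper [IS] also shows that if a simplicial polytope of maximum degree $\Delta$ has integer coordinates of size $L$, then its dual has a realization of size $O(nL^{3\Delta+9})$.

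### New results

**Theorem 1.**

(a) Every simplicial 3-polytope with $n$ vertices has a realization with integer coordinates of size $O(n^{45})$. It can be computed from the graph in polynomial time.

(b) Every simple 3-polytope with $n$ vertices has a realization with integer coordinates of size $n^{O(1)}$. More generally, this holds whenever each vertex lies on at most three non-triangular facets.

Call a polytope in the unit ball *$\delta$-separated* if each vertex has distance at least $\delta$ from the plane of each facet that does not contain it.

**Theorem 2.** There is an absolute constant $C$ such that every 3-polytope with $n$ vertices has an $n^{-C}$-separated realization.

Both theorems rest on a result about Tutte drawings, which are defined in Section 2. With unit weights, these drawings can have exponentially small faces. Write $[p,q,s]=\det(q-p,s-p)$ for points in the plane.

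**Theorem 3.** Let $G$ be a 3-connected plane graph with $n$ vertices and a triangular outer face. There are rational weights $\omega_e$ on the inner edges, with
$$\Omega(n^{-6.42})\le\omega_e\le 3n,$$
whose Tutte drawing $p$ has the following property. For every inner face $f$ and every edge $ab$ of $f$, some vertex $c$ of $f$ satisfies
$$|[p_a,p_b,p_c]|=\Omega(n^{-18.26}).$$

All implied constants are absolute, and we have not optimized the exponents.

We do not settle Ziegler's question for polytopes with a vertex on four or more non-triangular facets. Theorem 2 does cover these polytopes. The difficulty that remains for them is to round the vertices while keeping the facets exactly planar.

### Method

We cut the graph recursively along three-legged trees ("tripods") taken from a Schnyder wood. The recursion has depth $O(\log n)$, and the weights decrease by a constant factor per level. Areas in a Tutte drawing are probabilities for a random spanning forest, and we show that each level costs only a constant factor in these probabilities. Theorem 1(b) also needs a sieve and the Chinese remainder theorem.

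The plan of losing a constant factor per level of a shallow hierarchy, and then rounding, comes from [DS]. Recursive tripod decompositions, built from breadth-first search trees, are familiar from planar product structure theory [D+].

## 2. Tools

In Sections 2–5, $G$ is a 3-connected plane graph on a set $V$ of $n$ vertices, with outer triangle $r_1r_2r_3$ in counterclockwise order. We call the $r_i$ *roots* and write $I$ for the set of inner vertices. Fix
$$p_{r_1}=(0,0),\qquad p_{r_2}=(1,0),\qquad p_{r_3}=(0,1).$$
We use three known theorems.

**Tutte drawings** ([T]; for weights see [RG, Ch. 12]). Given positive weights $\omega_{uv}=\omega_{vu}$ on the inner edges, the equations
$$\sum_{u\sim v}\omega_{uv}(p_v-p_u)=0\qquad(v\in I)$$
have a unique solution. It is a plane straight-line drawing of $G$ with strictly convex faces.

**Maxwell–Cremona lifting** (see [RG, Ch. 13] or [RRS, §2]). For such a drawing there is a convex function $z$ on the outer triangle that vanishes on the boundary and equals an affine function $z_f$ on each inner face $f$. If $f$ is to the left and $g$ to the right of an inner edge $ab$, then
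$$z_f(x)-z_g(x)=\omega_{ab}\,[p_a,p_b,x].\tag{1}$$
The points $(p_v,z(p_v))$ are the vertices of a polytope with graph $G$.

**Schnyder drawings** (Schnyder [Sc], Felsner [Fe]; this is the "Three Wedges Property" in [BR, §2]). The graph $G$ has a plane straight-line drawing with an equilateral outer triangle and the following property. For $\{i,j,k\}=\{1,2,3\}$, let $K_i$ be the closed cone spanned by $r_i-r_j$ and $r_i-r_k$. Then each inner vertex $v$ has exactly one neighbour in $v+K_i$.

We also need a case of the all-minors matrix-tree theorem [Ch]; compare [Fo]. We include its proof.

Take directed weights $w(v,u)\ge0$ for $v\in I$ and $u\sim v$. Let $\mathcal L$ be the $I\times V$ matrix whose row $v$ is $\sum_u w(v,u)(e_v-e_u)$. For $W\subseteq I$, let $\mathcal L_W$ be its $W\times W$ submatrix.

A *forest on $W$* assigns a neighbour $F(v)$ to each $v\in W$ so that the arcs $v\to F(v)$ contain no directed cycle. Its weight is $\prod_{v\in W}w(v,F(v))$. In a forest on $I$, each vertex $v$ leads to a root $\pi(v)$, where $\pi(r_i)=r_i$. The forest *separates* three vertices if they lead to three different roots.

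**Lemma 4.**

(a) $\det\mathcal L_W$ is the total weight of the forests on $W$.

(b) Suppose $\det\mathcal L_I>0$, and let $x:V\to\mathbb R^2$ solve $\mathcal Lx=0$ with $x_{r_i}=p_{r_i}$. Choose a forest $F$ on $I$ with probability proportional to its weight. If $a,b,c$ are distinct vertices of an inner face, then
$$|[x_a,x_b,x_c]|=\Pr(F\text{ separates }a,b,c).$$

*Proof.* (a) Expand the determinant multilinearly in the rows. There is one term for each choice of a neighbour at each vertex of $W$. If the choice contains a directed cycle, the rows of the cycle sum to zero. Otherwise the matrix is unitriangular in a suitable vertex order.

(b) List the roots first. Let $M(a,b,c)$ be the square matrix obtained by placing the rows $e_a,e_b,e_c$ above $\mathcal L$, and put $M_0=M(r_1,r_2,r_3)$. The matrix $M(a,b,c)M_0^{-1}$ is block triangular. Its diagonal blocks are the matrix of barycentric coordinates of $x_a,x_b,x_c$ and an identity matrix. Hence
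$$\det M(a,b,c)=[x_a,x_b,x_c]\det\mathcal L_I.$$
Expand the left side as in (a), and apply this same identity to the $0/1$ weights of each forest. This gives
$$[x_a,x_b,x_c]=\mathbb E\,[p_{\pi(a)},p_{\pi(b)},p_{\pi(c)}].$$
The bracket on the right vanishes unless $F$ separates $a,b,c$. In that case $F$ contains three disjoint paths from the face to the outer triangle. By planarity these paths preserve cyclic order. So the bracket is $\pm1$, with a sign independent of $F$. ∎

## 3. A shallow decomposition into tripods

In this section we identify $G$ with a Schnyder drawing. Let $\beta_1,\beta_2,\beta_3$ be the barycentric coordinates. A nonzero step in $K_i$ increases $\beta_i$ and does not increase the other two coordinates.

Start at an inner vertex $v$ and repeatedly move to the unique neighbour in direction $K_i$. This gives a path $P_i(v)\subset v+K_i$ ending at $r_i$. The three paths from $v$ meet only at $v$, so they cut the triangle into three open regions. Let $\Omega_i(v)$ be the region bounded by $P_j(v)$, $P_k(v)$ and the edge $r_jr_k$. Since $\beta_i\le\beta_i(v)$ on its boundary,
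$$\beta_i<\beta_i(v)\quad\text{on }\Omega_i(v).\tag{2}$$

**Lemma 5.** If $u$ is a vertex in $\Omega_i(v)$, then none of the three paths from $u$ returns to $\Omega_i(v)$ after leaving it.

*Proof.* Take $i=1$. Place $r_2r_3$ on the $x$-axis, with $r_2$ on the left and $r_1$ above. Then $P_2(v)\cup P_3(v)$ is the graph of a function $g$. Its slopes lie in $[0,\sqrt3]$ to the left of $v$ and in $[-\sqrt3,0]$ to the right. We have $\Omega_1(v)=\{0<y<g(x)\}$.

Along $P_1(u)$, the coordinate $y$ increases and $y-g(x)$ does not decrease. So this path cannot return.

The path $P_2(u)$ moves left and weakly down. While it is to the right of $v$, the quantity $y-g(x)$ does not increase. Its first point on $\partial\Omega_1(v)$ therefore lies on $P_2(v)$. That point is a vertex, and from there on the path follows $P_2(v)$. The case of $P_3(u)$ is symmetric. ∎

We now build a ternary tree of *cells*. A cell $R$ is an open region bounded by a cycle of $G$, and this cycle is divided into paths called *sides*. Let $I(R)$ be the set of vertices in $R$. The cell of depth $0$ is the open triangle, and its sides are the outer edges. A cell with $I(R)=\emptyset$ is a leaf.

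If $|I(R)|=m>0$, choose $v\in I(R)$ such that
$$|\{u\in I(R):\beta_i(u)<\beta_i(v)\}|\le 2m/3\qquad(i=1,2,3).\tag{3}$$
Such a vertex exists because, for each $i$, fewer than $m/3$ vertices violate the inequality.

Follow each $P_i(v)$ until it first meets $\partial R$. We call these three paths *legs* and their last vertices *feet*. Their union is the *tripod* $Y_R$, with *centre* $v$. Its depth is the depth of $R$.

The feet are distinct, so $Y_R$ cuts $R$ into three cells, the *children* of $R$. To define their sides, cut the sides of $R$ at the feet. Each piece becomes a side of one child, and each leg becomes a side of two children. Thus every side is an outer edge or a subpath of a leg.

**Lemma 6.**

(a) The maximum depth $D$ of a leaf satisfies $D\le1+\log_{3/2}n$.

(b) No side of $R$ contains all three feet of $Y_R$.

(c) An edge of $G$ with both ends on one side is an edge of that side.

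*Proof.* (a) We show by induction that each cell is the intersection of the open triangle with some regions $\Omega_i(u)$. Suppose this holds for $R$, and let $v$ be the centre of $Y_R$. By Lemma 5, no path $P_j(v)$ returns to $R$ after its foot. Hence $R\setminus Y_R$ is the disjoint union of the three nonempty open sets $R\cap\Omega_i(v)$. These must be its three components, which completes the induction.

By (2) and (3), each child contains at most $\frac23|I(R)|$ vertices. The bound on $D$ follows.

(b) An outer edge has only two vertices. Consider instead a side contained in, say, a path $P_1(u)$. Along it, $\beta_2$ and $\beta_3$ both weakly decrease. But the feet $x_2\in P_2(v)$ and $x_3\in P_3(v)$ satisfy
$$\beta_2(x_2)>\beta_2(v)\ge\beta_2(x_3),\qquad \beta_3(x_3)>\beta_3(v)\ge\beta_3(x_2).$$
So they cannot both lie on this side.

(c) The claim is clear for outer edges. If $a$ precedes $b$ on a path $P_i(u)$, then $b\in a+K_i$. If $ab$ is an edge, uniqueness of the neighbour in $a+K_i$ shows that $b$ is the successor of $a$. ∎

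A tripod $Y$ *owns* the set $U(Y)$ of its vertices other than its feet. These sets partition $I$, and distinct tripods share no edge. Every vertex of $\partial R$ is a root or is owned by the tripod of a proper ancestor of $R$.

A *branch* is a path $R_0,\dots,R_k$ in the tree from the top cell to a leaf. Its tripods are $Y_i=Y_{R_i}$ for $0\le i<k$.

## 4. Proof of Theorem 3

### 4.1. The weights

The recursion subdivides a leg independently from its two sides. We first choose edge lengths that suit both subdivisions.

**Lemma 7.** There are rational lengths $\lambda_e\ge1/(3n)$ on the tripod edges such that every leg has total length $1$ and the following holds. Let $L$ be a leg of a tripod on a branch. If the feet of the tripods on that branch cut $L$ into $t+1$ pieces, then each piece has length at least $2^{-t}/3$.

*Proof.* Let $L$ be a leg of $Y_R$, and let $R',R''$ be the two children that have $L$ as a side.

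Put mass $1$ on the side $L$ of $R'$ and pass it down the subtree of $R'$. When a side is cut at $j$ interior feet, divide its mass equally among the $j+1$ pieces. Each piece receives a fraction at least $2^{-j}$. At a leaf, spread the mass of a side equally over its edges. This defines a probability distribution $\mu'$ on the edges of $L$.

Define $\mu''$ in the same way from $R''$. Let $\lambda$ be the average of $\mu'$, $\mu''$ and the uniform distribution on the edges of $L$. Then $\lambda_e\ge1/(3n)$.

If the branch passes through the third child of $R$, then $t=0$. Otherwise, suppose it passes through $R'$. Every later cell of the branch has at most one side contained in $L$, and new cut points of $L$ can arise only inside that side. So each final piece is a side obtained from $L$ by cutting at no more than $t$ feet. Its $\mu'$-mass is at least $2^{-t}$. ∎

For inner edges define
$$\omega_e=\begin{cases}9^{-d}/\lambda_e&\text{if $e$ lies in a tripod of depth }d,\\[2pt] 9^{-D}/(3n)&\text{if $e$ lies in no tripod.}\end{cases}\tag{4}$$
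Since $\log_{3/2}9<5.42$, these weights lie in the range stated in Theorem 3.

### 4.2. A model drawing

Given scalar or vector values on the vertices of $\partial R$, define their *hierarchical extension* to $I(R)$ as follows. Give the centre of $Y_R$ the mean of the values at the three feet. Interpolate along each leg, linearly with respect to $\lambda$. Then continue in the children.

Let $\hat p$ be the hierarchical extension of $p_{r_1},p_{r_2},p_{r_3}$ to all of $V$.

**Lemma 8.** For every inner face $f$ and every edge $ab$ of $f$, some vertex $c$ of $f$ satisfies $[\hat p_a,\hat p_b,\hat p_c]\ne0$.

*Proof.* We claim that $\hat p$ maps the boundary of each cell bijectively onto the boundary of a convex polygon, with the sides of the cell corresponding to the maximal straight sides of the polygon.

This holds at depth $0$. Suppose it holds for $R$. By Lemma 6(b), the images of the three feet are not collinear. Their centroid is therefore interior to the polygon. The segments from the centroid to the feet cut the polygon into three convex polygons, whose angles at the centre and at the feet are less than $\pi$. This proves the claim.

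The face $f$ lies in a leaf cell, so all its vertices are on the boundary of that cell. In particular their images are distinct. If the images were all collinear, the vertices would lie on one side. By Lemma 6(c), that side would then contain the cycle $\partial f$, which is impossible. ∎

The drawing $\hat p$ solves the system of Lemma 4 for the following directed *model weights*: $w(v,u)=\omega_{vu}$ if $vu$ is an edge of the tripod that owns $v$, and $w(v,u)=0$ otherwise. Indeed, the equations along a leg express linear interpolation. Since all legs have length $1$, the equation at a centre then says that it is the mean of the feet.

The corresponding random forest is easy to describe. A *trimming* of a tripod deletes two edges $e,e'$ on different legs and directs the remaining edges towards the feet. A forest of positive model weight is exactly a choice of one trimming for each tripod. Its weight is the product of the $\omega$-weights of the retained edges. So the trimmings are independent, and
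$$\Pr\nolimits_{\rm model}(e,e'\text{ are deleted})=\tfrac13\lambda_e\lambda_{e'}.\tag{5}$$

### 4.3. Each level costs a constant factor

From now on, $\mathcal L$ is the matrix for the symmetric weights (4). Put $Z(R)=\det\mathcal L_{I(R)}$, so that $Z(R)=1$ for a leaf.

For a tripod $Y$, let $Z(Y)$ be the total weight of its trimmings. Lemma 4(a), applied to the model weights, gives $Z(Y)=\det Q_Y$. Here $Q_Y$ is the matrix of the positive definite form
$$\mathcal E_Y(x)=\sum_{uv\in Y}\omega_{uv}(x_u-x_v)^2,\qquad x\in\mathbb R^{U(Y)},$$
with $x=0$ at the feet.

**Lemma 9.** If $R$ has tripod $Y$ and children $R',R'',R'''$, then
$$Z(R)\le\tfrac94\,Z(Y)\,Z(R')Z(R'')Z(R''').$$

*Proof.* Let $d\le D-1$ be the depth of $R$. No edge joins vertices inside different children. Hence
$$Z(R)=Z(R')Z(R'')Z(R''')\det S,$$
where $S$ is the Schur complement of $\mathcal L_{I(R)}$ onto $U(Y)$. The value $x^{\mathsf T}Sx$ is the minimum of
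$$\sum_{uv}\omega_{uv}(\tilde x_u-\tilde x_v)^2$$
over all extensions $\tilde x:V\to\mathbb R$ of $x$ that vanish outside $I(R)$.

We bound this minimum by taking the hierarchical extension inside each child. Every $\tilde x_u$ is then a linear function of $x$. It lies in the smallest interval $J(x)$ containing $0$ and all entries of $x$.

The edges that contribute are those of $Y$, those of descendant tripods, and those in no tripod. A descendant leg of depth $j$ with ends $s,t$ contributes exactly $9^{-j}(\tilde x_s-\tilde x_t)^2$. There are at most $3^{i+1}$ such legs of depth $d+i$. The edges in no tripod have total weight at most $9^{-D}$. Therefore
$$x^{\mathsf T}Sx\le\mathcal E_Y(x)+\sum_\alpha\gamma_\alpha\,\varphi_\alpha(x)^2,$$
where the $\varphi_\alpha$ are linear forms with $|\varphi_\alpha(x)|\le|J(x)|$, and the $\gamma_\alpha>0$ satisfy
$$\sum_\alpha\gamma_\alpha\le\sum_{i\ge1}3^{i+1}9^{-d-i}+9^{-D}\le\tfrac{29}{18}\,9^{-d}.$$

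Some two legs of $Y$ together attain both endpoints of $J(x)$. They form a path that begins and ends with value $0$, so the total variation of $x$ along it is at least $2|J(x)|$. On this path $\sum1/\omega_e=2\cdot9^d$. The Cauchy–Schwarz inequality gives
$$|J(x)|^2\le\tfrac12\,9^d\,\mathcal E_Y(x).$$
Consequently
$$\varphi_\alpha^{\mathsf T}Q_Y^{-1}\varphi_\alpha=\max_{x\ne0}\frac{\varphi_\alpha(x)^2}{\mathcal E_Y(x)}\le\tfrac12\,9^d.$$

The determinant is monotone on positive semidefinite matrices, and $\det(\mathrm{Id}+B)\le e^{\operatorname{tr}B}$ for such a matrix $B$. Hence
$$\frac{\det S}{\det Q_Y}\le\exp\Big(\sum_\alpha\gamma_\alpha\,\varphi_\alpha^{\mathsf T}Q_Y^{-1}\varphi_\alpha\Big)\le e^{29/36}<\frac94.\qquad∎$$

### 4.4. The area bound

Fix an inner face $f$ and an edge $ab$ of $f$, and take $c$ from Lemma 8. Let $R_0,\dots,R_k$ be the branch whose leaf contains $f$, and put $U=\bigcup_{i<k}U(Y_i)$.

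Let $\sigma$ be a choice of trimmings of $Y_0,\dots,Y_{k-1}$. It prescribes a path from every vertex of $U$ to a root. Each of $a,b,c$ is a root or lies in $U$, so $\sigma$ alone determines whether they are separated.

**Comparison with the model.** Let $\Pi$ be the product of $Z(R')$ over all cells $R'$ that are off the branch and whose parent is on it. The sets $I(R')$ partition $I\setminus U$, and no edge joins two of them. So $\Pi=\det\mathcal L_{I\setminus U}$.

By Lemma 4(a), the forests on $I$ that extend $\sigma$ have total weight $\omega(\sigma)\Pi$, where $\omega(\sigma)$ is the product of the weights of the retained edges. Applying Lemma 9 along the branch gives
$$Z(R_0)\le(9/4)^k\,\Pi\prod_{i<k}Z(Y_i).$$
Thus
$$\Pr\nolimits_\omega(\sigma)=\frac{\omega(\sigma)\Pi}{Z(R_0)}\ge(4/9)^k\frac{\omega(\sigma)}{\prod_{i<k}Z(Y_i)}=(4/9)^k\Pr\nolimits_{\rm model}(\sigma).\tag{6}$$

**The probability in the model.** By Lemmas 8 and 4(b), some choice $\sigma$ separates $a,b,c$.

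Cut the legs of $Y_0,\dots,Y_{k-1}$ at all feet of these tripods and at $a,b,c$. Call the pieces *gaps*. An interior vertex of a gap has degree two in $\bigcup Y_i$. So moving a deleted edge within its gap does not change whether $a,b,c$ are separated.

Let $g_i,g_i'$ be the gaps containing the two edges that $\sigma$ deletes from $Y_i$. By (5),
$$\Pr\nolimits_{\rm model}(a,b,c\text{ separated})\ge\prod_{i<k}\tfrac13\lambda(g_i)\lambda(g_i').$$
These $2k$ gaps lie on distinct legs. At most three of those legs have $a$, $b$ or $c$ in their interior, and for them we use $\lambda(g)\ge1/(3n)$. For the others, Lemma 7 gives $\lambda(g)\ge2^{-t}/3$. The numbers $t$ sum to at most $3k$, because each foot is interior to at most one leg. The product is therefore at least
$$3^{-k}\,3^{-2k}\,2^{-3k}\,n^{-3}=216^{-k}n^{-3}.$$

Now sum (6) over all separating $\sigma$ and apply Lemma 4(b) to the Tutte drawing:
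$$|[p_a,p_b,p_c]|\ge486^{-D}n^{-3}\ge\tfrac1{486}\,n^{-18.26}.$$
The last step uses Lemma 6(a) and $\log_{3/2}486<15.26$. This proves Theorem 3. ∎

## 5. Simplicial polytopes: proof of Theorem 1(a)

Write $\omega_0=9^{-D}/(3n)$ and $A=486^{-D}n^{-3}$ for the lower bounds just obtained on weights and doubled areas. Let $z$ be the lifting.

By (1), the gradients on adjacent faces differ by at most $3\sqrt2\,n$. There are fewer than $3n$ edges, so any two gradients differ by at most $H=13n^2$. The function $z$ has an interior minimum, so $0$ is a convex combination of gradients. Hence all gradients have length at most $H$.

The points
$$u_v=(p_v,\;z(p_v)/H)\in[0,1]^2\times[-1,0]\tag{7}$$
therefore realize $G$, and all facet planes have slope at most $1$. So far we have not assumed that $G$ is a triangulation.

Now assume that it is. If $abc$ and $bad$ are adjacent inner faces, then (1) gives
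$$|\det(u_b-u_a,u_c-u_a,u_d-u_a)|=\frac{\omega_{ab}\,|[p_a,p_b,p_c]|\,|[p_a,p_b,p_d]|}{H}\ge\tau,$$
where $\tau=\omega_0A^2/H=\Omega(n^{-44.94})$. Each projected face has doubled area at least $A\ge\tau$.

Round each $u_v$ to the nearest point of $N^{-1}\mathbb Z^3$, where $N=\lceil C_0/\tau\rceil$. The roots do not move. Each of these determinants and areas changes by $O(1/N)$. So all of them keep their signs if the absolute constant $C_0$ is large enough.

A piecewise linear map of the triangle that fixes the boundary and preserves the orientation of every face is a homeomorphism. The rounded projection is thus still a plane drawing of $G$. The rounded lifting vanishes on the boundary and has a strictly convex crease along every inner edge. It is therefore convex, and its domains of linearity are exactly the faces of $G$.

So the rounded points realize $G$. Multiplying by $N=O(n^{45})$ makes them integral. The Schnyder drawing, the decomposition and the weights can be computed in polynomial time, and the rest is rational linear algebra. ∎

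## 6. All polytopes: proof of Theorem 2

**Lemma 10.** Let $P$ be a $\delta$-separated 3-polytope with $n$ vertices.

(a) Any three vertices of a facet span a triangle of doubled area at least $\delta^2$.

(b) The dual of $P$ has a $\delta^2/(4n)$-separated realization.

(c) The unit normals of any three facets with a common vertex have determinant at least $\delta^5/(32n^3)$ in absolute value.

*Proof.* (a) Distinct vertices are at least $\delta$ apart. If $ab$ is an edge of the facet, then the line $ab$ lies in the plane of the neighbouring facet. Every other vertex $c$ of the facet is therefore at least $\delta$ from this line. This settles the triples that contain an edge.

For a general triple $a,b,c$, the distance from the line $ab$ is unimodal along the boundary arc from $a$ through $c$ to $b$. So we can replace $c$ by a neighbour of $a$ or $b$ on this arc without increasing the area. This argument does not use that $P$ lies in the unit ball.

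(b) Let $o$ be the mean of the vertices. The distance $d_f$ from $o$ to the plane of a facet $f$ lies in $[\delta/n,2]$. The polar of $P$ about $o$ has vertices $\phi_f=\nu_f/d_f$, where $\nu_f$ is the outer unit normal. Its facet planes are $\{y:\langle u-o,y\rangle=1\}$, one for each vertex $u$ of $P$.

If $u\notin f$, the distance from $\phi_f$ to this plane is
$$\frac{\operatorname{dist}(u,\operatorname{aff}f)}{d_f\,|u-o|}\ge\frac\delta4.$$
Since $|\phi_f|\le n/\delta$, scaling by $\delta/n$ proves (b).

(c) The three points $\phi_f$ lie on a facet of the polar, whose plane is at distance at least $1/2$ from the origin. By the argument for (a), they span doubled area at least $\delta^2/16$. Their determinant is thus at least $\delta^2/32$ in absolute value. Multiply by the three factors $d_f\ge\delta/n$. ∎

*Proof of Theorem 2.* By Euler's formula, the polytope or its dual has a triangular facet. The dual has fewer than $2n$ vertices. By Lemma 10(b), we may therefore assume that there is a triangular facet, and use the drawing of Theorem 3.

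Put $\varepsilon=A/2$. The drawing has diameter $\sqrt2$, so every edge has length at least $\varepsilon$. An inner face with an angle $\theta$ lies in a circular sector of radius $\sqrt2$ and area $\theta$. So every angle is at least $\varepsilon$.

Define the *slack* of a vertex $v$ with respect to an inner face $f$ as $s_f(v)=z(p_v)-z_f(p_v)$. For the outer face, define it as $-z(p_v)$. Each slack is an affine function on the polytope that is minimized exactly on its facet. Every vertex off the facet has a neighbour with smaller slack. Hence the least positive slack is attained at a vertex $v\notin f$ adjacent to some $a\in f$.

Suppose first that $f$ is an inner face. Of the two edges of $f$ at $a$, let $ab$ be the one making the smaller angle with $av$, where angles are measured outside $f$. This angle lies in $[\varepsilon,\pi-\varepsilon/2]$. So $p_v$ is strictly on the other side of the line $p_ap_b$ from $f$, and $ab$ is an inner edge. Let $g$ be the face across it. By convexity and (1),
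$$s_f(v)\ge z_g(p_v)-z_f(p_v)\ge\omega_0\varepsilon^2\sin(\varepsilon/2)\ge\omega_0\varepsilon^3/4.$$

Now let $f$ be the outer face, with $a=r_1$, say. An inner face $g$ containing the edge $r_1v$ misses another root, say $r_2$. We have $z_g\le0$ at all three roots. The barycentric coordinate of $p_v$ at $r_2$ is $|[p_{r_1},p_{r_3},p_v]|\ge\varepsilon\sin\varepsilon\ge\varepsilon^2/2$. Hence
$$-z(p_v)=-z_g(p_v)\ge\tfrac12\varepsilon^2\,s_g(r_2)\ge\omega_0\varepsilon^5/8.$$

In the realization (7), slacks are divided by $H$ and all slopes are at most $1$. Each vertex is therefore at least $\omega_0\varepsilon^5/(8\sqrt2H)$ from the plane of each facet not containing it. Scaling by $1/2$ puts the polytope in the unit ball. ∎

## 7. Rounding non-triangular facets: proof of Theorem 1(b)

Call a facet *big* if it is not a triangle. Theorem 1(b) follows from Theorem 2 and the next statement.

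**Proposition 11.** Let $P$ be a $\delta$-separated 3-polytope with $n$ vertices, where $\delta\le1$. If each vertex lies on at most three big facets, then $P$ has an integer realization of size $(n/\delta)^{O(1)}$.

We will choose integer planes for the big facets so that the required triples of planes meet in integer points. One could make the constant term of each plane divisible by the determinants at all its vertices. This is essentially the approach of [IS], and it gives an exponent that grows with the size of the facets. We instead make each facet responsible for at most ten vertices, whose determinants we arrange to be nearly coprime.

### 7.1. Setup

For a fixed unit vector $\nu$ and a uniformly random unit vector $e$ in $\mathbb R^3$, we have $\Pr(|\langle\nu,e\rangle|<t)=t$ for $0\le t\le1$. There are fewer than $2n$ facets. So we can rotate $P$ to make the last coordinate of every unit normal at least $1/(4n)$ in absolute value. The facet planes then have the form
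$$z=\langle q_f^*,x\rangle+c_f^*,\qquad x\in\mathbb R^2,\qquad |q_f^*|,\,|c_f^*|\le4n.$$

Call two big facets *adjacent* if they share a vertex. The resulting graph is planar. To see this, start from the planar incidence graph of big facets and vertices, and replace each vertex of $P$ by a clique on its at most three neighbours.

Order the big facets so that each has at most five earlier neighbours. Fix a proper colouring $\chi$ with colours $0,\dots,5$. A *triple* is a set of three big facets with a common vertex. It *ends* at its last member in the order. At most ten triples end at any facet.

Fix the absolute constants
$$E=1000,\qquad K=16^{8E},\qquad T=30!,\qquad m=T\cdot K!.$$
Call a prime *large* if it exceeds $K$. Let $N=\lceil(n/\delta)^{C_1}\rceil$, where $C_1$ is a sufficiently large absolute constant.

**Lemma 12.** Let $Q$ be a nonzero integer with $|Q|\le N^E$. For each large prime $\ell\mid Q$, forbid at most $15$ residue classes modulo $\ell$. Then every interval of length $\sqrt N$ contains at least $N^{1/4}$ integers that lie in a prescribed class modulo $m$ and avoid all forbidden classes.

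*Proof.* The number $r$ of these primes satisfies $K^r\le N^E$, so $16^r\le N^{1/8}$. By inclusion–exclusion and the Chinese remainder theorem, the count is at least
$$\frac{\sqrt N}{m}\prod_\ell\Big(1-\frac{15}\ell\Big)-16^r\ge\frac{\sqrt N}{m}2^{-r}-16^r\ge\frac{N^{3/8}}m-N^{1/8}\ge N^{1/4}.\qquad∎$$

### 7.2. Choosing the slopes

**Lemma 13.** There are points $q_f=(a_f,b_f)\in\mathbb Z^2$, one for each big facet, with $\|q_f-Nq_f^*\|_\infty\le\sqrt N$ and the following properties.

1. If $f$ and $g$ are adjacent, then $\gcd(a_f-a_g,\,b_f-b_g)$ divides $T$.
2. For each triple $\{f,g,h\}$, the determinant $\Delta=[q_f,q_g,q_h]$ is nonzero. It factors as $\Delta'\Delta''$, where $\Delta'\mid T$ and $\Delta''$ has only large prime factors.
3. The numbers $\Delta''$ of distinct triples ending at the same facet are coprime.

*Proof.* We require
$$q_f\equiv(\chi_f,\chi_f^2)\pmod m.$$
Consider a difference $a_f-a_g$ for adjacent facets, or the determinant of a triple. Each is congruent modulo $m$ to an integer $y$ with $0<|y|\le30$, namely a difference or a Vandermonde determinant of distinct colours. So it has the form $y(1+jK!)$ for an integer $j$, and the second factor has only large prime divisors. This proves property 2. For properties 1 and 3, it remains to exclude common large primes.

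We choose the points in order. We also keep the numbers $a_f$ distinct and keep any three of the points non-collinear. All coordinates will have absolute value at most $N^2$, so the two products $Q$ below are at most $N^E$ in absolute value.

*Choice of $a_f$.* For each triple $\{f,g,h\}$ ending at $f$ and each large prime $\ell\mid a_g-a_h$, require
$$a_f\not\equiv a_h\pmod\ell.\tag{8}$$
Apply Lemma 12 with $Q$ the product of these at most ten differences $a_g-a_h$.

Among the resulting values, avoid all earlier numbers $a_g$. The lines $q_gq_h$ belonging to these triples are distinct, and we also avoid the first coordinates of their intersection points. This removes at most $2n+45<N^{1/4}$ values, so a choice remains.

*Choice of $b_f$.* Up to sign, the determinant of a triple ending at $f$ is
$$(a_g-a_h)(b_f-b_h)-(b_g-b_h)(a_f-a_h)=\xi b_f+\zeta,\qquad \xi=a_g-a_h\neq0.$$
This polynomial in $b_f$ has at most one root modulo any large prime $\ell$. That is clear if $\ell\nmid\xi$. If $\ell\mid\xi$, then property 1 for $g,h$ and condition (8) give $\ell\nmid\zeta$.

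The real root of the polynomial is the height of the line $q_gq_h$ above $a_f$. By the choice of $a_f$, distinct triples give distinct real roots. So the resultants $\xi_1\zeta_2-\xi_2\zeta_1$ of pairs of these polynomials are nonzero.

Let $Q$ be the product of these at most $45$ resultants and of the differences $a_f-a_g$ over the earlier neighbours $g$ of $f$. For each large prime dividing $Q$, forbid the roots of the at most ten polynomials and the classes of the at most five numbers $b_g$. Lemma 12 leaves at least $N^{1/4}$ values of $b_f$. At most $2n^2$ of them put $q_f$ on a line through two earlier points. Choose any other value.

A large prime violating property 1 would divide some $a_f-a_g$. A large prime violating property 3 would divide a resultant. In either case it divides $Q$, and the offending class has been forbidden. ∎

### 7.3. Choosing the constant terms

Put $M=T^2N^{50}$.

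**Lemma 14.** There are integers $c_f$ with $|c_f-MNc_f^*|\le M$ such that the planes $z=\langle q_f,x\rangle+c_f$ have the following properties. The planes of any two adjacent big facets share an integer point, and the planes of any triple meet in an integer point.

*Proof.* We take every $c_f$ in $T^2\mathbb Z$. For adjacent $g,h$, property 1 shows that
$$\langle q_g-q_h,x\rangle=c_h-c_g$$
has a solution $x_0\in T\mathbb Z^2$. The intersection line of the two planes therefore has an integer point above
$$x_0+t\,(q_g-q_h)^\perp\tag{9}$$
for every integer $t$. Here $\perp$ denotes rotation by a right angle.

Choose the $c_f$ in order. For a triple $\{f,g,h\}$ ending at $f$, the plane of $f$ meets this line at the parameter
$$t=\pm\frac{c_h-c_f-\langle q_f-q_h,x_0\rangle}{\Delta'\Delta''}.$$
The numerator is divisible by $T$, and hence by $\Delta'$. So $t$ is an integer as soon as $c_f$ lies in one particular class modulo $\Delta''$.

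There are at most ten such moduli. They are coprime to each other and to $T^2$, and each is at most $N^5$ in absolute value. By the Chinese remainder theorem, the admissible values of $c_f$ contain an arithmetic progression with difference at most $M$. Choose the term nearest to $MNc_f^*$. ∎

### 7.4. Proof of Proposition 11

The map $(x,z)\mapsto(x/M,\,z/(MN))$ sends $\mathbb Z^3$ to a lattice $\Lambda$. It sends the planes of Lemma 14 to the *new planes*
$$z=\langle q_f/N,x\rangle+c_f/(MN).$$
Their coefficients differ from those of the original planes by at most $N^{-1/2}$.

Let $u$ be a vertex of $P$. Choose three facets at $u$ that include all big facets at $u$. Use the new planes for the big ones and the original planes for the others. By Lemma 10(c) and Cramer's rule, these three planes meet in a point $u'$ with
$$|u'-u|\le(n/\delta)^{O(1)}N^{-1/2}.$$
The implied exponent does not depend on $C_1$.

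Within distance $O(n/N)$ of $u'$ there is a point of $\Lambda$ on the new planes of all big facets at $u$:

- If there are three such facets, then $u'\in\Lambda$ by Lemma 14.
- If there are two, use the points (9). After scaling, their horizontal spacing is $|q_g-q_h|/M\le1/N$, and their line has slope $O(n)$.
- If there is one, round the first two coordinates to $M^{-1}\mathbb Z^2$ and stay on its plane.
- If there is none, round all three coordinates.

Move $u$ to this point. Every big facet remains planar, and each vertex moves by at most $\eta=(n/\delta)^{O(1)}N^{-1/2}$.

It remains to check the combinatorial type. Fix three vertices of a facet $f$. By Lemma 10(a), the determinant they form with any vertex outside $f$ is at least $\delta^3$ in absolute value. The motion changes it by $O(\eta)$, so it keeps its sign when $C_1$ is large enough. Hence the moved vertices of $f$ span a facet of the new convex hull, and all other moved vertices lie strictly on its inner side.

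Vertices and edges of $P$ are intersections of facets, so they remain vertices and edges. Each of the facets just found is thus bounded by its old cycle, and each edge of that cycle lies in two of them. Since the dual graph of a polytope is connected, there are no further facets.

The new polytope is therefore combinatorially equivalent to $P$. Undoing the scaling gives integer coordinates of size at most $2MN=(n/\delta)^{O(1)}$. This proves Proposition 11, and with it Theorem 1(b). ∎
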